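\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ot}{\tilde{O}}
\newcommand{\Nout}{N^{\mathrm{out}}}
\newcommand{\vin}{\mathrm{in}}
\newcommand{\vout}{\mathrm{out}}
\newcommand{\Search}{\textnormal{\textsc{Search}}}

\title{Deterministic Local Cuts with Optimal Queries\\ in Near-Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the local edge connectivity problem we are given a vertex $x$ of a directed graph and integers $k$ and $\nu$. If $x$ lies in a set of volume at most $\nu$ with fewer than $k$ outgoing edges, we must find some set with fewer than $k$ outgoing edges. Forster, Nanongkai, Saranurak, Yang and Yingchareonthawornchai [SODA '20] gave a randomized algorithm with $O(\nu k^2)$ time and $O(\nu k)$ queries. The known deterministic bounds are exponential in $k$ or at least $\nu^{3/2}$.

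We give a \emph{deterministic} algorithm with $O(\nu k\log^2\nu)$ time and $O(\nu k)$ queries, and we show that even randomized algorithms need $\Omega(\nu k)$ queries. The same upper bounds hold for local vertex cuts. There are two applications.
\begin{enumerate}
\item A randomized algorithm that decides $k$-vertex connectivity in $\ot(mk)$ time in directed graphs and in $\ot(m+nk^2)$ time in undirected graphs.
\item A deterministic algorithm that finds the maximal $k$-edge connected subgraphs of a directed graph in $\ot(km^{3/2}+n)$ time.
\end{enumerate}
\end{abstract}

\section{Introduction}

Let $x$ be a vertex of a directed graph $G=(V,E)$ that is given by adjacency lists. We want to know whether a few edges cut off a small region around $x$, and we want to find out without reading the rest of the graph. For positive integers $k$ and $\nu$, call $L\subseteq V$ a \emph{target} if
\begin{equation}\label{eq:target}
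x\in L,\qquad |E(L,V-L)|<k,\qquad \vol(L)\le\nu,
\end{equation}
where $\vol(L)$ counts the edges whose tail is in $L$. An algorithm for the \emph{local edge connectivity} problem (LocalEC) has to
\begin{itemize}
\item produce a set with fewer than $k$ outgoing edges, whose volume may exceed $\nu$, or
\item report that no target exists.
\end{itemize}

Chechik et al.~\cite{CHILP} solved this problem deterministically in $k^{O(k)}\nu$ time. Nanongkai et al.~\cite{NSY} solved its vertex version deterministically in $\ot(\nu^{3/2}k)$ time, where $\ot$ hides polylogarithmic factors. Forster et al.~\cite{FNSYY} then gave a Monte Carlo algorithm with $O(\nu k^2)$ time and $O(\nu k)$ queries, whose output has volume at most $130\nu k$. To our knowledge their bound has not been improved. It is the one used in recent work on incremental vertex connectivity~\cite{AHKR}, important separators~\cite{ALLS} and property testing~\cite{PPRV}. We make the dependence on $k$ linear and remove the randomness.

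\begin{theorem}[Main Result]\label{thm:main}
There is a deterministic algorithm that, given a vertex $x$ of a directed graph and positive integers $k$ and $\nu$, makes $O(\nu k)$ queries, runs in $O(\nu k\log^2\nu)$ time, and outputs either
\begin{itemize}
\item a set $S\ni x$ with $|E(S,V-S)|<k$ and $\vol(S)\le 5\nu k$, or
\item the symbol $\bot$, in which case no set satisfies \eqref{eq:target}.
\end{itemize}
In particular, $S\ne V$ if the graph has more than $5\nu k$ edges.
\end{theorem}

The query bound cannot be improved, even in the weaker setting of~\cite[Theorem~1.1]{FNSYY}, where the algorithm is randomized and its output need not contain $x$.

\begin{theorem}\label{thm:lower}
Let $\nu\ge2k$. Suppose that a randomized algorithm always outputs either $\bot$ or a set $\emptyset\ne S\subsetneq V$ with $|E(S,V-S)|<k$, and that it outputs a set with probability at least $3/4$ whenever a target exists. Then it makes $\Omega(\nu k)$ queries on some directed multigraph, which can be taken arbitrarily large. If $\nu\ge2(k+2)^2$, the graph can be taken simple.
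\end{theorem}

The running time in Theorem~\ref{thm:main} is thus optimal up to a factor $\log^2\nu$. We do not know how to remove this factor, and for $k=o(\log^2\nu)$ the randomized algorithm of~\cite{FNSYY} is still faster. We have not tried to optimize constants, and ours are large. Table~\ref{tab} summarizes the bounds.

\begin{table}[htbp]
\centering
\begin{tabular}{cccc}
\textbf{Running time} & \textbf{Cuts} & \textbf{Deterministic} & \textbf{Reference}\\\hline
$k^{O(k)}\nu$ & edge & yes & \cite{CHILP}\\
$\ot(\nu^{3/2}k)$ & vertex & yes & \cite{NSY}\\
$O(\nu k^2)$ & edge, vertex & no & \cite{FNSYY}\\
$O(\nu k\log^2\nu)$ & edge, vertex & yes & \textbf{here}\\
$\Omega(\nu k)$ & edge & lower bound & \textbf{here}
\end{tabular}
\caption{Exact local cut detection in directed graphs.}\label{tab}
\end{table}

\paragraph{(Global) Vertex Connectivity.}
Forster et al.\ used local cuts to decide $k$-vertex connectivity in $\ot(mk^2)$ time for directed graphs and $\ot(m+nk^3)$ time for undirected graphs. We save a factor $k$ in both cases.

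\begin{theorem}\label{thm:vc}
There is a Monte Carlo algorithm that decides, with high probability, whether a simple graph is $k$-vertex connected. It takes $\ot(mk)$ time on directed graphs and $\ot(m+nk^2)$ time on undirected graphs.
\end{theorem}

Algorithms based on almost-linear-time maximum flow take $m^{1+o(1)}k$ time on directed graphs~\cite{CMT,Qua} and $m^{1+o(1)}$ time on undirected graphs~\cite{LNPSY}; see also~\cite{FLSW} for directed edge cuts. Theorem~\ref{thm:vc} has only polylogarithmic overhead, so it is mainly of interest for subpolynomial $k$.

\paragraph{Maximal $k$-Edge Connected Subgraphs.}
For sparse directed graphs, these subgraphs can be found deterministically in $k^{O(k)}\ot(m^{3/2})$ time~\cite{CHILP} and with randomization in $\ot(k^{3/2}m^{3/2})$ time~\cite{FNSYY}. We improve the dependence on $k$ in both bounds.

\begin{theorem}\label{thm:sub}
The maximal $k$-edge connected subgraphs of a simple directed graph can be computed deterministically in $O(km^{3/2}\log^2m+n)$ time.
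\end{theorem}

\paragraph{Techniques.}
The algorithm of~\cite{FNSYY} reverses $k$ paths from $x$ to random sinks. Each search may cross all of the $\Theta(\nu k)$ edges seen before, which explains the bound $\nu k^2$. The flow-based algorithms of~\cite{OZ,NSY} also route flow to sinks that are spread over the graph.

We place $k$ units of excess on $x$, but do not insist on bringing them to sinks. However the excess is moved, a target retains at least one unit, and its outgoing residual capacity is smaller than its excess. In one phase we either find a cut or shrink the excess of every target by a constant factor. After $O(\log k)$ phases without a cut, there can be no target.

Within a phase, excess may stop at a vertex $v$ if it reserves an \emph{escape flow} from $v$ to twice as many edges as a target can hold. This flow is never sent. It only reserves capacity, $200$ times the amount of excess that stops. If $v$ is in a target, half of the escape flow must leave it, so little excess can stop there. A stopping place is found by a constant number of searches of size $O(\nu)$, and the cost of failed searches is paid by rising labels. A phase splits the excess into tiny pieces. To keep this from compounding, we prove a deterministic rounding lemma that restores a constant denominator and increases the excess of every target by at most $0.2\%$.

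Several ingredients are classical. We use exponential edge lengths as in~\cite{AAFPW,GK}, labels raised by unsuccessful searches as in push-relabel~\cite{GT} and real-time search~\cite{Korf}, a ball-growing stopping rule~\cite{Awe}, and cycle cancelling~\cite{ST,KP}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:ec} proves Theorem~\ref{thm:main}, and Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:lvc} treats local vertex cuts. The two applications are in Sections~\ref{sec:vc} and~\ref{sec:sub}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G=(V,E)$ is a directed graph with $n$ vertices and $m$ edges. It may have loops and parallel edges, except in Sections~\ref{sec:lvc}--\ref{sec:sub}. We write $\delta(S)=|E(S,V-S)|$, and $\Nout(S)$ for the set of heads of the edges in $E(S,V-S)$. A partition $(L,S,R)$ of $V$ is a \emph{separation triple}, and $S$ is a \emph{vertex cut}, if $L,R\neq\emptyset$ and $E(L,R)=\emptyset$. The graph is \emph{$k$-edge connected} if $\delta(S)\ge k$ whenever $\emptyset\ne S\subsetneq V$. It is \emph{$k$-vertex connected} if $n>k$ and every vertex cut has at least $k$ vertices.

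A \emph{query} $(v,i)$ returns the $i$th outgoing edge of $v$, or says that there is none. Our algorithm reads lists from the front and stores the answers, at a cost of $O(\log\nu)$ time per query. We use a word RAM whose words can hold $n$, $m$, $k$ and $\nu$. In asymptotic bounds, logarithms are taken to be at least~$1$.

\paragraph{Preflows.}
Fix $x$ and $k$. A \emph{preflow} is a function $f\colon E\to[0,1]$ whose \emph{excess}
\[
\ex_f(v)=k\,[v=x]+\sum_{e\text{ enters }v}f(e)-\sum_{e\text{ leaves }v}f(e)
\]
is nonnegative at every vertex. The total excess is $k$. An edge $e=(u,v)$ has two \emph{residual arcs}: $(u,v)$ of capacity $1-f(e)$ and $(v,u)$ of capacity $f(e)$. Let $\res_f(S)$ be the total capacity of the residual arcs leaving $S$, and let $\ex_f(S)=\sum_{v\in S}\ex_f(v)$.

Call $S$ \emph{deficient} if $x\in S$ and $\delta(S)<k$. A target is a deficient set of volume at most $\nu$. The next lemma is the fractional form of the path-reversal observation in~\cite{CHILP,FNSYY}.

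\begin{lemma}\label{lem:identity}
For every preflow $f$ and every $S\subseteq V$,
\[
\res_f(S)-\ex_f(S)=\delta(S)-k\,[x\in S].
\]
Hence $S$ is deficient if and only if $\ex_f(S)>\res_f(S)$, and then $\ex_f(S)\ge1$.
\end{lemma}
\begin{proof}
If $\phi$ is the net flow out of $S$, then $\res_f(S)=\delta(S)-\phi$ and $\ex_f(S)=k[x\in S]-\phi$. The right-hand side of the identity is an integer, and it is negative exactly when $S$ is deficient.
\end{proof}

We need two known tools.

\begin{fact}[Cycle cancelling~\cite{ST,KP}]\label{fact:cycle}
Let $h$ assign numbers with a common denominator, of $O(1)$ words each, to the $s$ edges of a directed graph. In $O(s\log s)$ time one can compute an assignment $h'$ with the same denominator and the same net inflow at every vertex, such that $\lfloor h(e)\rfloor\le h'(e)\le\lceil h(e)\rceil$ for all $e$ and the edges with $h'(e)\notin\mathbb Z$ form an undirected forest. If $h$ is a circulation, then $h'$ is integral.
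\end{fact}

One inserts the fractional edges into a dynamic forest, and pushes flow around each cycle that closes until one of its edges becomes integral. The last sentence holds because flow conservation fails at a leaf of the forest.

\begin{fact}[\cite{OMSW,PT}]\label{fact:dijkstra}
If all lengths are powers of two between $1$ and $\nu^{O(1)}$, and distances are at most $\nu^{O(1)}$, then Dijkstra's algorithm can be run deterministically in constant time per relaxed edge.
\end{fact}

Following~\cite{OMSW}, one keeps a first-in-first-out queue for each length. Each queue is sorted, because vertices are scanned in order of distance. The $O(\log\nu)$ queue fronts are stored in a dynamic fusion node~\cite{PT}, which supports updates and minimum queries in constant time. A binary heap would cost an extra factor $\log\log\nu$.

\section{Local Edge Connectivity}\label{sec:ec}

In this section we prove Theorem~\ref{thm:main}. Set
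\[
C=10^7,\qquad M=6C\nu k,\qquad T=\lceil101\log_2M\rceil .
\]
We may assume that $k\le\nu$ and $CT\le\nu$. Indeed, if $k>\nu$, a target exists exactly when $x$ has out-degree at most $\nu$, and then $\{x\}$ is one. If $k\le\nu<CT$, then $\nu$ is bounded by a constant. The vertices reachable from $x$ inside a target again form a target, so exhaustive search takes constant time in this case.

A preflow is \emph{coarse} if all its values are multiples of $1/C$. Every preflow that we construct is supported on the $O(\nu k)$ edges read so far, and its values have a common denominator of size $\nu^{O(1)}$. The following two lemmas are stated for such preflows.

\begin{lemma}[Moving the excess]\label{lem:move}
Let $f$ be a coarse preflow, let $1\le\Gamma\le k$, and put $\mu=4\nu k/\Gamma+CTk\le5\nu k$. There is a deterministic algorithm that reads at most $\mu$ edges, takes $O(\mu\log^2\nu+\nu k\log\nu)$ time, and returns either a deficient set of volume at most $\mu$ or a preflow $f'$ with
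\[
\ex_{f'}(L)\le0.99\,\ex_f(L)+0.005\,\Gamma\qquad\text{for every target }L.
\]
\end{lemma}

\begin{lemma}[Rounding]\label{lem:round}
Given a preflow $f$ supported on $s$ edges, one can compute deterministically in $O(s\log s)$ time a coarse preflow $g$, supported on a subset of these edges, with
\[
\ex_g(S)\le1.002\,\ex_f(S)\qquad\text{for every deficient set }S.
\]
\end{lemma}

\begin{algorithm}[htbp]
\caption{LocalEC$(x,k,\nu)$}\label{alg:main}
$f\gets0$, $\Gamma\gets k$.\;
\While{$\Gamma\ge1$}{
  Apply Lemma~\ref{lem:move} to $f$ and $\Gamma$. If it returns a set $S$, \Return $S$.\;
  Let $f$ be the result of applying Lemma~\ref{lem:round} to the preflow $f'$ that it returned.\;
  $\Gamma\gets0.997\,\Gamma$.\;
}
\Return $\bot$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Algorithm~\ref{alg:main}. A returned set is deficient and has volume at most $5\nu k$. For a target $L$, the bound $\ex_f(L)\le\Gamma$ holds initially. Every iteration preserves it, since $1.002\cdot0.995\le0.997$. If $\bot$ is returned, then $\ex_f(L)<1$, which contradicts Lemma~\ref{lem:identity}. So in that case no target exists.

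There are $O(\log k)$ iterations, which we call \emph{phases}. Their values of $\mu$ sum to $O(\nu k+k\log\nu\log k)=O(\nu k)$. This bounds the number of edges read. Every vertex that we query is $x$ or the head of such an edge, so it also bounds the number of queries that hit the end of a list. The total time is $O(\nu k\log^2\nu+\nu k\log\nu\log k)=O(\nu k\log^2\nu)$.
\end{proof}

\subsection{Description of a Phase}\label{sec:phase}

Fix $f$ and $\Gamma$ as in Lemma~\ref{lem:move}, and set
\[
B=2C\nu,\qquad b=\Big\lceil\frac{4\nu}{CT\Gamma}\Big\rceil,\qquad J=\lceil\log_2B\rceil+2,\qquad\eta=\frac1{201}.
\]
Replace each residual arc of capacity $i/C$ by $i$ parallel \emph{links}, and put $C\ex_f(v)$ \emph{tokens} on each vertex $v$. There are $Ck$ tokens. Links and tokens stay fixed during the phase. The links with tail $v$ are known once the adjacency list of $v$ has been read, because all edges that carry flow were read earlier. A set $S$ is left by $C\res_f(S)$ links, and
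\begin{equation}\label{eq:links}
\#\{\text{links with tail in }S\}=C\big(\vol(S)+\ex_f(S)-k\,[x\in S]\big).
\end{equation}
In particular, at most $C\nu=B/2$ links have their tail in a given target.

Each link $a$ has a \emph{load} $y(a)$ and a \emph{length} $\ell(a)=2^{\lfloor y(a)\rfloor}$. Each vertex $v$ has a \emph{label} $\pi(v)$. Loads and labels start the phase at $0$ and never decrease. Edges of $G$ can be \emph{marked}, and all of them start the phase unmarked. An edge is read, if necessary, at the moment it is marked. We maintain the two sums
\[
\Pi=\sum_vC\ex_f(v)\,\pi(v),\qquad\Lambda=M+\sum_a(\ell(a)-1).
\]

The phase consists of $T$ \emph{rounds}. In each round, every token in turn makes one \emph{attempt}. An attempt of a token at vertex $s$ proceeds as follows.
\begin{enumerate}
\item Let the \emph{scale} $\lambda$ be the smallest of $1,2,4,\dots$ that exceeds $\pi(s)$. Call $\Search(s,\lambda)$ (Algorithm~\ref{alg:search}). The call either returns or is \emph{interrupted}. An interrupt aborts all active recursive calls.
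\item If $\Pi>\Lambda$, end the phase and return the set given by Lemma~\ref{lem:level}.
\item If the call returned, go back to step 1.
\item Otherwise compute flows $p$ and $q$ on the links, as described below, and add $\eta\,(p(a)+200\,q(a))$ to the load of every link $a$. This ends the attempt.
\end{enumerate}

\begin{algorithm}[htbp]
\caption{$\Search(v,\theta)$ at scale $\lambda$, with $r=\lambda/200$ and $\xi=r/(2J)$}\label{alg:search}
\For{$j=0,1,2,\dots$}{
  $\theta_j\gets\theta+j\xi$, $n_j\gets0$. Start a new \emph{run} of Dijkstra's algorithm with $d(v)=0$.\;
  \While{\textnormal{this run has reached a vertex that it has not settled}}{
    Settle such a vertex $u$ with smallest $d(u)$.\;
    \If{$d(u)+\pi(u)<\theta_j$}{
      \eIf{$d(u)\ge r$}{
        $\Search(u,\theta_j-d(u))$, at the same scale.\;
      }{
        \emph{Scan} $u$. First mark the unmarked outgoing edges of $u$ one by one, and \textbf{interrupt} as soon as the current attempt has marked $b$ edges.\label{line:mark}\;
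        Then relax the links with tail $u$ one by one, adding $1$ to $n_j$ for each, and \textbf{interrupt} as soon as $n_j=B$.\label{line:relax}\;
      }
    }
  }
  $\pi(u)\gets\max\{\pi(u),\,\theta_j-d(u)\}$ for every $u$ scanned in this run.\label{line:raise}\;
  \lIf{$j\ge1$ \textnormal{and} $n_j\le2n_{j-1}$}{\Return}
}
\end{algorithm}

For step 4, compute a shortest-path tree from $s$ in the graph of all links relaxed during the attempt. There are two cases.
\begin{itemize}
\item \emph{The interrupt came from line~\ref{line:relax}}, in a run started at a vertex $v$. We say that the attempt \emph{stops at} $v$. Let $p$ send one unit from $s$ to $v$ along the tree. Let the \emph{escape flow} $q$ send $1/B$ from $v$ to the tail of each of the $B$ links relaxed in that run, along the Dijkstra tree of the run.
\item \emph{The interrupt came from line~\ref{line:mark}.} Let $p$ send $1/b$ from $s$, along the tree, to the tail of each of the $b$ edges marked in this attempt. Let $q=0$.
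\end{itemize}
In both cases $0\le p(a),q(a)\le1$, so a load rises by at most $1$ in one attempt.

There are at most $CkT$ attempts, so at most $CkTb\le\mu$ edges are marked in the phase. Let $U$ be the set of vertices for which line~\ref{line:mark} is completed at some point. Every vertex with a positive label is in $U$. By \eqref{eq:links},
\begin{equation}\label{eq:U}
\vol(U)\le\mu,\qquad\#\{\text{links with tail in }U\}\le C(\mu+k)\le M.
\end{equation}

\subsection{Analysis of the Search}

Lengths do not change during steps 1--3 of an attempt. We first bound the lengths of the routes that a search can find.

\begin{lemma}\label{lem:short}
Consider a call $\Search(s,\lambda)$ from step 1, together with its recursive calls. The recursion depth is at most $400$, and all thresholds $\theta_j$ are below $2\lambda$. Every scanned vertex can be reached from $s$ by a path of relaxed links of length at most $3\lambda$.
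\end{lemma}
\begin{proof}
If a call starts run $j\ge2$, then $n_i>2n_{i-1}$ for $1\le i<j$, so $2^{j-2}\le n_{j-1}<B$. Hence always $j\le J$ and $\theta_j\le\theta+r/2$. A recursive call at $u$ has $d(u)\ge r$, so its parameter $\theta'=\theta_j-d(u)$ satisfies
\[
0\le\pi(u)<\theta'\le\theta+r/2-d(u)\le\theta-d(u)/2 .
\]
The parameter starts at $\lambda$. So the distances $d(u)$ along a chain of recursive calls sum to less than $2\lambda=400r$, and each of them is at least $r$. A scanned vertex is at distance less than $r$ from the start of its run.
\end{proof}

The scales within an attempt are nondecreasing. If $\lambda$ is the last one, then the flows of step 4 exist and satisfy
\begin{equation}\label{eq:cost}
\sum_a\ell(a)p(a)\le3\lambda,\qquad\sum_a\ell(a)q(a)\le\lambda/200 .
\end{equation}

\begin{lemma}\label{lem:feasible}
After line~\ref{line:raise} in run $j$ of $\Search(v,\theta)$, we have $\pi(v)\ge\theta_j$. Moreover, at all times
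\begin{equation}\label{eq:feasible}
\pi(u)\le\ell(a)+\pi(w)\qquad\text{for every link }a=(u,w).
\end{equation}
\end{lemma}
\begin{proof}
We use induction over the executions of line~\ref{line:raise}. After this line, every vertex $w$ settled in the run has $\pi(w)\ge\theta_j-d(w)$. Indeed, either this held when $w$ was settled, or a recursive call at $w$ returned and the induction hypothesis applies, or $w$ was scanned. Taking $w=v$ gives the first claim.

Suppose that line~\ref{line:raise} increases $\pi(u)$, and let $a=(u,w)$ be a link. Then $a$ was relaxed, so $w$ was settled with $d(w)\le d(u)+\ell(a)$. Therefore
\[
\pi(u)=\theta_j-d(u)\le\ell(a)+\theta_j-d(w)\le\ell(a)+\pi(w).
\]
All other changes only increase the right-hand side of \eqref{eq:feasible}.
\end{proof}

The next lemma shows that the calls that return are paid for by the labels. Each relaxation is counted only for the call that performs it, and not for its ancestors.

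\begin{lemma}\label{lem:work}
Suppose that all scales in the phase are at most $\nu^{O(1)}$. Then the calls that return relax $O(\mu\log^2\nu)$ links in total. The calls that are interrupted relax $O(\nu)$ links per attempt.
\end{lemma}
\begin{proof}
If a call starts run $j\ge1$, then $n_0+\dots+n_{j-1}\le2n_{j-1}<2B$. An interrupted call thus relaxes at most $3B$ links, and at most $400$ calls are interrupted in an attempt.

Now let a call $\Search(v,\theta)$ return after run $j$. It relaxes at most $4n_{j-1}$ links. We charge them to the vertices scanned in run $j-1$, each vertex $u$ paying $4$ for every link with tail $u$. Let $d(u)$ be the distance of such a vertex in that run. When $u$ was scanned, we had $\pi(u)<\theta_{j-1}-d(u)<2\lambda$. When the call returns, we have $\pi(v)\ge\theta_j$. Applying \eqref{eq:feasible} along a path of length $d(u)$ from $v$ to $u$ gives $\pi(u)\ge\theta_j-d(u)$ at that moment. So during the call, $\pi(u)$ rises by more than $\xi$ from a value below $2\lambda$.

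Calls of the same recursion depth are disjoint in time. For a fixed scale and depth, $u$ is therefore charged at most $2\lambda/\xi+1=O(\log\nu)$ times. There are $O(\log\nu)$ scales and $O(1)$ depths. Only vertices of $U$ are charged, and by \eqref{eq:U} they are the tails of $O(\mu)$ links.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:move}}

The test in step 2 separates two outcomes: large labels reveal a cut, and small labels keep the loads low.

\begin{lemma}\label{lem:level}
If $\Pi>\Lambda$, then a deficient set of volume at most $\mu$ can be found in $O(\mu\log\nu)$ time.
\end{lemma}
\begin{proof}
For $z\ge0$ let $S_z=\{v:\pi(v)>z\}\subseteq U$. By \eqref{eq:feasible} and \eqref{eq:U},
\[
\int_0^\infty C\res_f(S_z)\,dz=\sum_{a=(u,w)}\max\{0,\pi(u)-\pi(w)\}\le\sum_{a=(u,w),\,u\in U}\ell(a)\le\Lambda .
\]
On the other hand, $\int_0^\infty C\ex_f(S_z)\,dz=\Pi>\Lambda$. So some $S_z$ has $\ex_f(S_z)>\res_f(S_z)$, and it is deficient by Lemma~\ref{lem:identity}. We find it by sorting the vertices by label and sweeping.
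\end{proof}

\begin{lemma}\label{lem:load}
Throughout the phase, every load is at most $50\eta T$, and all lengths and scales are at most $\nu^{O(1)}$.
\end{lemma}
\begin{proof}
Let $D=M+\sum_a(2^{y(a)}-1)$, so that $D\ge\Lambda\ge M\ge Ck$. For $0\le\Delta\le1$ we have $2^{y+\Delta}-2^y\le2\cdot2^{\lfloor y\rfloor}\Delta$. By \eqref{eq:cost}, an attempt with last scale $\lambda$ therefore increases $D$ by at most $8\eta\lambda$. If its token is at $s$, then $\lambda\le2\pi(s)+1$.

Let $D_0$ be the value of $D$ at the start of a round, and consider the moment after some attempt in this round. Each token has made at most one attempt in the round, and labels never decrease. The last test in step 2 gave $\Pi\le\Lambda\le D$. Hence
\[
D-D_0\le8\eta\,(2\Pi+Ck)\le24\eta D .
\]
Since $1/(1-z)\le2^{2z}$ for $0\le z\le1/2$, we get $D\le2^{48\eta}D_0$. Thus $D\le M\,2^{48\eta T}=\nu^{O(1)}$ at all times. Using $\log_2M\le2\eta T$, we obtain $y(a)\le\log_2D\le50\eta T$. Finally, when a scale is chosen it is at most $2\Pi+1\le2D+1$.
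\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:move}]
We run the phase of Section~\ref{sec:phase}. It reads only marked edges, of which there are at most $\mu$.

\emph{Running time.} Whenever the call in step 1 returns, Lemma~\ref{lem:feasible} gives $\pi(s)\ge\lambda$, so the next scale is at least $2\lambda$. By Lemma~\ref{lem:load}, an attempt executes step 1 only $O(\log\nu)$ times. There are $O(k\log\nu)$ attempts, so by Lemma~\ref{lem:work} the phase has $O(\mu\log^2\nu+\nu k\log\nu)$ relaxations.

Every recursive call is caused by a relaxation. Apart from marking, each call takes constant time plus constant time per relaxation, by Fact~\ref{fact:dijkstra}. The same fact and subtree sums give $p$ and $q$ in time linear in the number of relaxations and marks of the attempt. Labels are multiples of $1/(400J)$ and loads are multiples of $1/(201bB)$, so all numbers have $O(\log\nu)$ bits. This proves the time bound.

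\emph{The new preflow.} If the phase ends in step 2, we are done by Lemma~\ref{lem:level}. Otherwise let $\bar p$ and $\bar q$ be the sums of the flows $p$ and $q$ over all attempts. By Lemma~\ref{lem:load},
\begin{equation}\label{eq:cong}
\bar p(a)\le50T\qquad\text{and}\qquad\bar q(a)\le T/4\qquad\text{for every link }a.
\end{equation}
Obtain $f'$ from $f$ by sending $\bar p(a)/(50CT)$ along each link $a$. This amount is at most $1/C$, so residual capacities are respected. Each token made $T$ attempts, so each vertex sends away exactly $1/50$ of its excess. Hence $f'$ is a preflow, and its values are multiples of $1/(50CTb)$.

\emph{The excess of a target.} Let $L$ be a target. It keeps $0.98\ex_f(L)$, and it receives excess in two ways.

First, each attempt that stops at a vertex of $L$ delivers $1/(50CT)$. At most $B/2$ links have their tail in $L$, so at least half of the escape flow of such an attempt ends outside $L$. This attempt therefore contributes at least $1/2$ to the sum of $\bar q$ over the $C\res_f(L)$ links leaving $L$. By \eqref{eq:cong} there are at most $CT\res_f(L)/2$ such attempts. Together they deliver at most $\res_f(L)/100$, which is less than $\ex_f(L)/100$ by Lemma~\ref{lem:identity}.

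Second, an edge is marked at most once, and then at most $1/(50CTb)$ is delivered to its tail on its account. At most $\nu$ edges have their tail in $L$, so this adds at most $\nu/(50CTb)\le\Gamma/200$.

In total, $\ex_{f'}(L)\le0.99\ex_f(L)+0.005\,\Gamma$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}

Rounding a flow value can create an error of up to $1/C$. This is harmless if it can be charged to a constant amount of excess or of outgoing residual capacity. The difficulty comes from arcs of tiny capacity and from tiny amounts of excess, so we deal with these before rounding. Let $\tau=1/4000$. Only $x$ and the endpoints of edges in the support of $f$ need to be handled explicitly.

\paragraph{Step 1: a forest.}
By Fact~\ref{fact:cycle} we may assume that the edges with fractional flow form a forest $F$. This changes no excess. An edge of $F$ is \emph{balanced} if both of its residual arcs have capacity at least $1/4$. Every other edge of $F$ has a \emph{weak} arc, of capacity below $1/4$, and a \emph{strong} arc. A \emph{block} is a connected component of the graph on $V$ formed by the balanced edges. This classification stays fixed from now on.

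\paragraph{Step 2: pushing away small excesses.}
Since $F$ is a forest, the blocks can be ordered so that every weak arc goes from an earlier block to a later one. Process them in this order. If the current excess of a block is at most $\tau$, send as much of it as possible out along the weak arcs that leave the block. The balanced edges of the block can bring the excess to the tails of these arcs, because $\tau\le1/4$. This takes linear time in total. Call the resulting preflow $h$.

Each edge changes once, by at most $\tau$, and an arc gains capacity only if it had capacity at least $1/4$. So $\res_h(S)\le(1+4\tau)\res_f(S)$ for all $S$. For a deficient set $S$, Lemma~\ref{lem:identity} gives
\begin{equation}\label{eq:step2}
\ex_h(S)=\ex_f(S)+\res_h(S)-\res_f(S)\le\ex_f(S)+4\tau\res_f(S)\le1.001\ex_f(S).
\end{equation}
Both arcs of a balanced edge still have capacity at least $1/8$. Call a block $A$ \emph{empty} if $\ex_h(A)=0$, \emph{light} if $0<\ex_h(A)\le\tau$, and \emph{heavy} otherwise. A block receives nothing after it has been processed. Hence all weak arcs leaving a light block are saturated.

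\begin{lemma}\label{lem:count}
Let $S$ be deficient. Let $\alpha$ be the number of light or heavy blocks that meet $S$, and let $\beta$ be the number of balanced edges with exactly one endpoint in $S$. Then $\alpha+\beta\le8025\ex_h(S)$.
\end{lemma}
\begin{proof}
Let $F'\subseteq F$ consist of the edges that are still fractional in $h$. It contains all balanced edges. For $A\subseteq V$, let $c(A)$ be the total capacity of the residual arcs of $F'$ that leave $A$, and put
\[
z(A)=c(A)-\ex_h(A).
\]
This is an integer, by Lemma~\ref{lem:identity} and because all other arcs have integral capacity.

If $A$ is an empty block and an edge of $F'$ joins it to another block, then $z(A)=c(A)>0$, so $z(A)\ge1$. Now let $A$ be a light block. The arcs of $F'$ that leave it are all strong. Say their capacities are $1-w_1,\dots,1-w_d$, where $0<w_i<1/4$. Since $z(A)$ is an integer, $\sum_iw_i+\ex_h(A)$ is a positive integer. Hence $d\ge4$, and $z(A)\ge3-\tau>2$.

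Split $S$ into \emph{pieces}, the connected components formed by the balanced edges inside $S$. A piece is \emph{special} if it is a heavy block or a proper subset of a block. Every other piece is an entire light or empty block. Consider a component $Q$ of $F'[S]$ that contains a light block, and let $A_1,\dots,A_t$ be its pieces. They are joined by $t-1$ edges of $F'$, and the two arcs of an edge have total capacity $1$. Therefore
\[
\sum_{i=1}^t\big(z(A_i)-1\big)=z(Q)-1<c(Q)-\ex_h(Q).
\]
On the left, a light block contributes at least $1$, an empty block at least $0$, and a special piece $A_i$ at least $-1-\ex_h(A_i)$. So the number of light blocks in $Q$ is at most $c(Q)$ plus the number of special pieces in $Q$. The arcs counted by $c(Q)$ leave $S$. Summing over $Q$, we find that $S$ contains at most $\sigma+\res_h(S)$ light blocks, where $\sigma$ is the total number of special pieces. Hence $\alpha\le2\sigma+\res_h(S)$.

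Write $e=\ex_h(S)$, so that $\res_h(S)<e$. Each edge counted by $\beta$ has an arc of capacity at least $1/8$ leaving $S$, so $\beta\le8e$. Each piece that is a proper subset of a block contains the endpoint in $S$ of such an edge. At most $e/\tau$ heavy blocks lie inside $S$. Thus $\sigma\le\beta+e/\tau\le4008e$, and $\alpha+\beta\le(2\cdot4008+1+8)e=8025e$.
\end{proof}

\paragraph{Step 3: rounding.}
Root the tree of balanced edges of each block. We extend $h$ to a circulation, using a copy $\hat v$ of every vertex $v$ and one more vertex $\omega$. Add
\begin{itemize}
\item an edge $(v,\hat v)$ with value $\ex_h(v)$, for every $v$;
\item a \emph{tree edge} $(\hat v,\hat u)$ whenever $u$ is the parent of $v$, whose value is the total excess in the subtree of $v$;
\item a \emph{root edge} $(\hat v,\omega)$ with value $\ex_h(A)$, whenever $v$ is the root of a block $A$;
\item an edge $(\omega,x)$ with value $k$.
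\end{itemize}
Multiply this circulation by $C$, apply Fact~\ref{fact:cycle}, and divide by $C$. Every value moves to a neighboring multiple of $1/C$, and values that were already multiples of $1/C$ do not move. Let $g$ be the restriction of the result to $E$. Then $\ex_g(v)$ is the new value on $(v,\hat v)$, which is nonnegative. So $g$ is a coarse preflow, and its support is contained in that of $f$.

Let $S$ be deficient. Both before and after rounding, the excess of $S$ equals the net flow out of $\{\hat v:v\in S\}$ along tree edges and root edges. Exactly $\beta$ tree edges cross the boundary of this set. At most $\alpha$ root edges with nonzero value leave it, and root edges with value zero do not change. By Lemma~\ref{lem:count} and \eqref{eq:step2},
\[
\ex_g(S)\le\ex_h(S)+\frac{\alpha+\beta}{C}\le\Big(1+\frac{8025}{10^7}\Big)\cdot1.001\ex_f(S)\le1.002\ex_f(S).
\]
The three steps take $O(s\log s)$ time. This proves Lemma~\ref{lem:round} and completes the proof of Theorem~\ref{thm:main}.\qed

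\section{A Matching Query Lower Bound}\label{sec:lower}

We hide one exit edge in each of $k$ gadgets, so that an algorithm must find most of them before it can answer $\bot$. Hidden exit edges also underlie the property testing lower bounds of Palit et al.~\cite{PPRV}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The vertex $x$ has $k$ outgoing edges, one into each of the disjoint gadgets $W_1,\dots,W_k$. For multigraphs, a gadget is a single vertex with $d=\lfloor\nu/2\rfloor$ parallel edges to $x$. For simple graphs, it is a complete directed graph on $s=\lfloor\sqrt{\nu/2}\rfloor\ge k+2$ vertices, each with an edge to $x$, and $d=s^2$. In both cases a gadget has volume $d=\Theta(\nu)$, with $k+d\le\nu$. Every nonempty subset of a gadget has at least $k$ outgoing edges, and a gadget stays strongly connected when one edge is deleted. Add a complete directed graph $Z$ on any number of vertices greater than $k$, with an edge from every vertex of $Z$ to every vertex outside $Z$. Fix $z\in Z$.

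For each $i$, independently choose a uniformly random position $p_i$ among the $d$ list entries of $W_i$. Let $G_0$ be obtained by changing the head of the edge at $p_i$ to $z$, for all $i$. Let $G_i$ be the same graph, except that position $p_i$ is left unchanged. In $G_i$, the set $\{x\}\cup W_i$ is a target.

The graph $G_0$ is $k$-edge connected. To see this, let $\emptyset\neq S\subsetneq V$. If $S$ meets $Z$, then at least $k$ edges with tail in $Z$ leave $S$. If $S$ avoids $Z$ and contains $x$, use the $k$ edge-disjoint paths from $x$ to $z$ through the gadgets. Otherwise, at least $k$ edges leave $S$ from any gadget that it meets.

So the algorithm must output $\bot$ on $G_0$. Its executions on $G_0$ and $G_i$ agree until it queries $p_i$. Hence on $G_0$ it queries $p_i$ with probability at least $3/4$. Now fix its random bits and all $p_j$ with $j\ne i$. The execution on $G_i$ does not depend on $p_i$. So $p_i$ is among the first $\lfloor d/2\rfloor$ distinct positions of $W_i$ that are queried with probability at most $1/2$. Therefore, with probability at least $1/4$, the algorithm makes more than $d/2$ queries to $W_i$ on $G_0$. Summing over $i$, its expected number of queries on $G_0$ is at least $kd/8$.
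\end{proof}

\section{Local Vertex Connectivity}\label{sec:lvc}

We pass to vertex cuts by the usual vertex splitting, as in~\cite[Section~4]{FNSYY}. For the global algorithm it helps to be able to keep one vertex on the far side of the cut. Let $Y$ be either empty or a single vertex $y\ne x$. Call $A\subseteq V$ \emph{admissible} if $x\in A$, $|\Nout(A)|<k$, and $Y$ is disjoint from $A\cup\Nout(A)$.

\begin{theorem}\label{thm:lvc}
There is a deterministic algorithm that, given $x$, $Y$, $k$ and $\nu$, makes $O(\nu k)$ queries and runs in $O(\nu k\log^2\nu)$ time. It either outputs an admissible set of volume at most $15\nu k$, or correctly reports that no admissible set has volume at most $\nu$.
\end{theorem}
\begin{proof}
Let $G'$ have an edge $(v_\vin,v_\vout)$ for each $v\in V$ and an edge $(u_\vout,v_\vin)$ for each $(u,v)\in E$. If $Y=\{y\}$, replace each edge into $y_\vin$ by $k$ parallel copies, and then add $15\nu k+1$ loops at each of $y_\vin$ and $y_\vout$. The lists of $G'$ can be generated as they are read. Apply Theorem~\ref{thm:main} to $G'$ with seed $x_\vout$ and parameters $k$ and $3\nu$.

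Suppose that $L$ is admissible and $\vol(L)\le\nu$. We may discard the vertices of $L$ that are not reachable from $x$ inside $L$, and then $|L|+|\Nout(L)|\le\nu+1$. Take both copies of every vertex in $L$, and the in-copies of the vertices in $\Nout(L)$. This set has $|\Nout(L)|<k$ outgoing edges and volume at most $2\nu+1\le3\nu$. So the algorithm does not output $\bot$.

Suppose that it outputs $S$, and let $A=\{v:v_\vout\in S\}$. Then $x\in A$ and $\vol(A)\le15\nu k$. Each $w\in\Nout(A)$ gives a path $u_\vout,w_\vin,w_\vout$ that leaves $S$. These paths are edge-disjoint, so $|\Nout(A)|<k$. If $Y=\{y\}$, the loops keep both copies of $y$ out of $S$, and the parallel edges then rule out an edge from $A$ to $y$. So $A$ is admissible.
\end{proof}

\begin{corollary}
Let $k\le n/2$ and $\nu<m/(45k)$. Within the same bounds, one can deterministically either find a vertex cut of size less than $k$, or certify that there is no separation triple $(L,S,R)$ with $x\in L$, $|S|<k$ and $\vol(L)\le\nu$.
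\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:lvc} with $Y=\emptyset$, and suppose that it returns $A$. If $A\cup\Nout(A)\ne V$, output $\Nout(A)$. Otherwise $|A|\ge n/2$ and $m\le\vol(A)+kn$. If all vertices of $A$ had out-degree at least $k$, we would get $m\le3\vol(A)\le45\nu k$, a contradiction. So some vertex of $A$ has out-degree less than $k$, and we output its out-neighbors.
\end{proof}

\section{Vertex Connectivity}\label{sec:vc}

We follow the sampling scheme of~\cite{NSY,FNSYY}, with one change. That scheme treats cuts of large volume by separate flow computations, which would cost $mk^2$ here. Instead we use Theorem~\ref{thm:lvc} for every volume.

\begin{proof}[Proof of Theorem~\ref{thm:vc}]
Let $G$ be directed. If some in- or out-degree is below $k$, then $G$ is not $k$-vertex connected. If $k>n/2$, use the $\ot(mn)$-time Monte Carlo algorithm of~\cite{HRG}. Otherwise, do the following in both $G$ and its reverse. For each power of two $\nu\le2m$, sample $\Theta((m/\nu)\log n)$ pairs $(x,y)$, where $x$ is the tail of a uniformly random edge and $y$ is an independent uniformly random vertex. For each pair with $x\neq y$, apply Theorem~\ref{thm:lvc} with $Y=\{y\}$. Answer ``no'' if some call returns a set, and ``yes'' otherwise. This takes $O(mk\log^4n)$ time.

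A returned set $A$ gives a vertex cut $\Nout(A)$ of size less than $k$, so the answer ``no'' is always correct. Conversely, let $(L,S,R)$ be a separation triple with $|S|<k$. Reversing the graph if necessary, we may assume that $|R|\ge|L|$, and so $|R|\ge n/4$. Consider the value $\nu$ with $\nu/2<\vol(L)\le\nu$. A sampled pair has $x\in L$ and $y\in R$ with probability at least $\nu/(8m)$. With high probability some pair does. Then $L$ is admissible for that pair, and a set is returned.

If $G$ is undirected, first compute in linear time a spanning subgraph with $O(nk)$ edges that is $k$-vertex connected if and only if $G$ is~\cite{NI}. Then replace each edge by two opposite edges and proceed as above.
\end{proof}

\section{Maximal $k$-Edge Connected Subgraphs}\label{sec:sub}

We use the scheme of Chechik et al.~\cite{CHILP}, and add a degree test that makes the locally found pieces cheaper to process. We also use Gabow's deterministic algorithm~\cite{Gab}. In $O(km\log n)$ time it either certifies that a graph is $k$-edge connected, or finds a nonempty proper vertex set with fewer than $k$ outgoing edges.

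\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Output and remove the isolated vertices, so that $n\le2m$, and let $\nu=\lceil\sqrt m\rceil$. Keep a list of vertices, initially $V$. Whenever an edge is deleted, add its endpoints to the list. Alternate the following two steps until the graph is empty.
\begin{enumerate}
\item While the list is nonempty, take a vertex $v$ off it. If $v$ is still in the graph, apply Theorem~\ref{thm:main} with seed $v$ to the current graph and to its reverse. If a set $S\ni v$ is returned, delete all edges between $S$ and the other vertices, solve the problem on $G[S]$ as described below, and remove $S$.
\item Run Gabow's algorithm on each weakly connected component. If the component is $k$-edge connected, output it and remove it. Otherwise delete all edges between the set found and the rest of the component.
\end{enumerate}
To solve the problem on $G[S]$, first repeatedly remove a vertex of out-degree less than $k$ and output it as a singleton. Then split what remains recursively with Gabow's algorithm.

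We only ever split along a cut that has fewer than $k$ edges in one direction, and no $k$-edge connected subgraph crosses such a cut. Every output is $k$-edge connected or a single vertex. So the outputs are exactly the maximal $k$-edge connected subgraphs.

Step 1 makes $O(m)$ local calls overall, which take $O(m\nu k\log^2m)$ time. A piece $G[S]$ has $m_S\le5\nu k$ edges, so at most $5\nu$ of its vertices survive the degree test. It therefore needs $O(\nu)$ calls to Gabow's algorithm, each taking $O(km_S\log m)$ time. All pieces together cost $O(\nu km\log m)$.

We claim that when step 1 ends, no nonempty set $L$ has $\delta(L)<k$ and $\vol(L)\le\nu$. Otherwise, consider the last time that a vertex $v\in L$ was taken off the list. No edge with tail in $L$ has been deleted since then. So $L$ was a target for $v$ at that time, and $v$ would have been removed. The same argument applies to the reverse graph.

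Hence, if step 2 splits a component into $X$ and $X'$ with $\delta(X)<k$, then more than $\nu$ edges have their tail in $X$, and more than $\nu$ edges have their head in $X'$. Each side thus keeps at least $\nu$ fewer edges than the component had. So step 2 is executed $O(m/\nu)$ times, each time at cost $O(km\log m)$. The total is $O(km^{3/2}\log^2m+n)$.
\end{proof}

\end{document}
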